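\documentclass[12pt]{amsart}
\usepackage{amssymb, amsthm}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\rem}{rem}
\DeclareMathOperator{\quo}{quo}

\begin{document}

\title[A Pfister Bound for Positive Polynomials]{A Pfister Bound for Positive Polynomials on Compact Real Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a polynomial which is strictly positive on a compact real algebraic variety of dimension $d$ is a sum of $2^{d+8}$ squares of polynomials. The bound depends on neither the polynomial nor the variety. It differs only by a constant factor from Pfister's bound, which allows denominators. We obtain bounds of the same size for the number of squares in Schm\"udgen's Positivstellensatz, in the Fej\'er--Riesz theorem in several variables, and in Reznick's solution of Hilbert's seventeenth problem with uniform denominators. The proof removes the denominators by a clutching construction.
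\end{abstract}

\maketitle
\thispagestyle{empty}
\allowdisplaybreaks

There are two classical ways of certifying that a real polynomial $f$ is positive. Artin's solution \cite{artin} of Hilbert's seventeenth problem writes $f$ as a sum of squares of rational functions. Pfister \cite{pfister} showed that $2^{d}$ squares suffice on a variety of dimension $d$, however complicated $f$ may be. If the set of real points is compact and $f$ is strictly positive on it, then by Schm\"udgen's theorem \cite{schmudgen} no denominators are needed. Closely related statements are Putinar's theorem \cite{putinar}, Reznick's theorem on positive definite forms \cite{reznick}, and the Fej\'er--Riesz theorem for strictly positive trigonometric polynomials in several variables (\cite{dritschel}, \cite{geronimo}). In all of these the number of squares obtained depends on $f$. Knese \cite{knese} points out that the known proofs of the last theorem control that number only through a lower bound for $f$. The problem is thus whether one can dispense with denominators and still have a number of squares independent of $f$. We know of no published bound of this kind for any compact real variety of dimension at least two. We solve the problem here in all dimensions.

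We find that if $A$ is a finitely-generated $\R$-algebra of dimension $d$ whose set of real points is compact, then every strictly positive element of $A$ is a sum of $2^{d+8}$ squares in $A$ (Theorem \ref{main}). The algebra may be singular, reducible or non-reduced. The theorem is deduced from a sharper result for the unit ball in $\R^{d}$. A polynomial that is strictly positive on the ball has the form
\[ f=q^{2}(1-|x|^{2})+v_{1}^{2}+\dots+v_{m}^{2}, \qquad m=2^{d+3}, \]
with polynomials $q$ and $v_{i}$ (Theorem \ref{ball}).

It follows that each multiplier in Schm\"udgen's theorem can be taken to be a sum of $2^{d+8}$ squares. A strictly positive trigonometric polynomial in $d$ variables is a sum of $2^{d+7}$ squared moduli of polynomials. A positive definite form in $d+1$ variables becomes a sum of $2^{d+8}$ squares of forms after multiplication by a suitable power of $|x|^{2}$. We also obtain a Weierstrass theorem: every continuous map from a compact real variety of dimension $d$ to the sphere $S^{m}$, where $m>2^{d+8}$, is a uniform limit of polynomial maps with values in $S^{m}$.

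The earlier work closest to ours is that of Mah\'e \cite{mahe}. He obtained bounds of order $2^{d}$ with denominators that have no real zeros, and the question is how to remove these. Without denominators, the known general bounds grow with the degrees involved (\cite{clr}; see \cite{dritschel2}, \cite{addendum} for trigonometric polynomials in two variables). For forms of fixed degree such growth is unavoidable \cite{scheiderer}.

Both of our hypotheses are needed, by results of Choi, Dai, Lam and Reznick \cite{cdlr}. They showed that there is no bound on the length of sums of squares on a variety with a regular real point of dimension at least three. So strict positivity cannot be dropped. They also found strictly positive sums of squares of unbounded length in $\R[x,y]$, so compactness cannot be dropped.

Our method resembles Peterka's proof \cite{peterka} that finitely-generated projective modules over the $\theta$-deformed 3-sphere are free. There the algebra is written as a pullback, and a module is described, following Milnor \cite{milnor}, by a clutching matrix over the overlap. That matrix is then reduced to a product of generators, each of which extends over one of the two pieces. Our two pieces are the complement of the zero set of a denominator and a formal neighborhood of that zero set. We exhibit $f$ as a value of a quadratic module clutched from two standard ones by an Eichler transformation. We write this transformation as a product of generators, and we show that each generator extends over the first piece to any prescribed accuracy. The extension uses the theorem for the ball in one variable fewer, and this drives an induction.

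\section*{acknowledgments}

Besides the clutching scheme of \cite{milnor}, we borrow several ideas. Section 1 is essentially due to Mah\'e \cite{mahe}. Clutching along a formal neighborhood is familiar from \cite{beauville}. Section 2 follows the usual pattern of strong approximation for orthogonal groups. Proposition \ref{onevariable} is a version with parameters of Cassels' theorem \cite{cassels}; its proof combines Kneser's neighboring lattices \cite{kneser} with the idea behind Harder's theorem on quadratic spaces over a line (see \cite{lamserre}). Proposition \ref{bounded} is the argument of Berr and W\"ormann \cite{berr}, with the squares counted.

\section{Sums of Squares with Denominators}

In this section we fix notation and collect what we need about representations with denominators.

\begin{definition}
An \emph{affine algebra} is a finitely-generated commutative $\R$-algebra $A$. Its set of \emph{real points} $X(A)$ is the set of $\R$-algebra homomorphisms $A\rightarrow\R$, with the Euclidean topology. We call $f\in A$ \emph{strictly positive} if $f>0$ at every point of $X(A)$. We write $\Sigma_{m}(A)$, or $\Sigma_{m}$, for the set of sums of $m$ squares in $A$.
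\end{definition}

For $v,v'\in A^{m}$ we put $\ip{v}{v'}=\sum v_{i}v'_{i}$ and $|v|^{2}=\ip{v}{v}$. Dimension means Krull dimension, and the zero ring has dimension $-1$. We allow $X(A)$ to be empty. The following is the only deep result that we use.

\begin{theorem}
\label{artinpfister}
(Artin \cite{artin}, Pfister \cite{pfister}; see Chapter XI of \cite{lam}). Let $A$ be an affine domain of dimension at most $d$, and let $f\in A$ be nonnegative on $X(A)$. Then $f$ is a sum of $2^{d}$ squares in the field of fractions of $A$.
\end{theorem}

The total ring of fractions of a reduced affine algebra is a finite product of such fields. So we have:

\begin{cor}
\label{generic}
Let $A$ be a reduced affine algebra of dimension at most $d$, where $d\geq0$, and let $f\in A$ be nonnegative on $X(A)$. Then there are $t\in A$ and $g\in A^{2^{d}}$ with $t^{2}f=|g|^{2}$ and $\dim A/tA\leq d-1$.
\end{cor}

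The next two lemmas are variants of results in \cite{mahe}. We include proofs so as to have the exact form that we need. Put
\[ \ell(d)=2^{d+1}+d. \]

\begin{lemma}
\label{level}
If $\dim A\leq d$ and $X(A)$ is empty, then $-1\in\Sigma_{\ell(d)}(A)$.
\end{lemma}
\begin{proof}
We use induction on $d$, starting with the zero ring. Suppose first that $A$ is reduced. Corollary \ref{generic} gives $t^{2}+|g|^{2}=0$. The inductive hypothesis for $A/tA$ gives $1+|a|^{2}=th$, with $a\in A^{\ell(d-1)}$ and $h\in A$. Squaring the second equation, we get
\[ -1=2|a|^{2}+(|a|^{2})^{2}+|hg|^{2}. \]
This is a sum of $\ell(d-1)+1+2^{d}=\ell(d)$ squares.

For general $A$ we thus find $a\in A^{\ell(d)}$ such that $\eta=1+|a|^{2}$ is nilpotent. By the binomial series $1-\eta$ is the square of a unit $u$, and then $|u^{-1}a|^{2}=-1$.
\end{proof}

\begin{lemma}
\label{regular}
Let $\dim A\leq d$, and let $f\in A$ be strictly positive. Then there are a strictly positive $s\in A$ and a vector $g\in A^{2^{d+1}-1}$ with $s^{2}f=|g|^{2}$.
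\end{lemma}
\begin{proof}
For any $s$ and $g$, put $\eta=s^{2}f-|g|^{2}$ and $S=s^{2}f+|g|^{2}$. Then
\begin{equation}
\label{newton}
S^{2}f=|2sfg|^{2}+\eta^{2}f,
\end{equation}
and $S$ is strictly positive if $s$ is.

We again use induction on $d$, starting with the zero ring. Suppose that $A$ is reduced, and write $t^{2}f=|g_{0}|^{2}$ as in Corollary \ref{generic}. By induction there are $s_{1}\in A$, strictly positive on $X(A/tA)$, and $g_{1}\in A^{2^{d}-1}$ with $s_{1}^{2}f\equiv|g_{1}|^{2}$ modulo $t$. Take $s=s_{1}^{2}+t^{2}$ and $g=s_{1}g_{1}$. Then $s$ is strictly positive on $X(A)$, and $\eta=th$ for some $h\in A$. So (\ref{newton}) reads $S^{2}f=|2sfg|^{2}+|hg_{0}|^{2}$, a sum of $2^{d+1}-1$ squares.

For general $A$ we thus find a pair $(s,g)$ of the required kind for which $\eta$ is nilpotent. By (\ref{newton}), replacing $(s,g)$ by $(S,2sfg)$ replaces $\eta$ by $\eta^{2}f$. After finitely many replacements $\eta=0$.
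\end{proof}

\begin{prop}
\label{mahe}
Let $\dim A\leq d$, and let $f\in A$ be strictly positive. Then there are $a\in A^{\ell(d)}$ and $g\in A^{2^{d+1}-1}$ with
\[ (1+|a|^{2})^{2}f=|g|^{2}. \]
\end{prop}
\begin{proof}
Take $s$ and $g$ from Lemma \ref{regular}. Since $X(A/sA)$ is empty, Lemma \ref{level} gives $1+|a|^{2}=sh$. Replace $g$ by $hg$.
\end{proof}

\section{Clutching Construction}

Throughout this section $A$ is an affine domain, and $\delta\in A$ is neither zero nor a unit. We write $\hat{A}$ for the $\delta$-adic completion of $A$.

The element $\delta$ is not a zero-divisor in $\hat{A}$, and $A\cap\delta^{k}\hat{A}=\delta^{k}A$ for all $k$. So we have a pullback diagram of inclusions
\[ \xymatrix{A \ar[d] \ar[r] & A[1/\delta] \ar[d] \\ \hat{A} \ar[r] & \hat{A}[1/\delta].} \]
We make $\hat{A}[1/\delta]$ a topological ring by taking the sets $\delta^{k}\hat{A}$ as a basis of neighborhoods of $0$. The subring $\hat{A}$ is open.

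Let $V$ be a free $A$-module of finite rank with a symmetric bilinear form $\ip{\cdot}{\cdot}$, which need not be unimodular. We write $V[1/\delta]$, $\hat{V}$ and $\hat{V}[1/\delta]$ for its extensions to the other three rings. By an isometry we mean a linear automorphism that preserves the form.

\begin{definition}
For an isometry $\gamma$ of $\hat{V}[1/\delta]$, the \emph{clutched module} is
\[ M(\gamma)=\{z\in V[1/\delta] : \gamma z\in\hat{V}\}. \]
We call $\gamma$ \emph{approximable} if it is an entrywise limit of isometries of $V[1/\delta]$.
\end{definition}

Products of approximable isometries are approximable. The next proposition says that clutching by an approximable isometry does not enlarge the set of values of the form.

\begin{prop}
\label{values}
If $\gamma$ is approximable and $z\in M(\gamma)$, then there is $z'\in V$ with $\ip{z'}{z'}=\ip{z}{z}$.
\end{prop}
\begin{proof}
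Since $\hat{V}$ is open, there is an isometry $\alpha$ of $V[1/\delta]$ with $\alpha z\in\hat{V}$. Then $z'=\alpha z$ lies in $V[1/\delta]\cap\hat{V}=V$.
\end{proof}

Our clutching maps will be of the following kind. If $\ip{\nu}{\nu}=1$, let $R_{\nu}$ be the reflection $z\mapsto z-2\ip{\nu}{z}\nu$. Fix $e\in\hat{V}$ with $\ip{e}{e}=0$. For $u\in\hat{V}[1/\delta]$ orthogonal to $e$, the \emph{Eichler transformation} $E(u)$ is the isometry
\[ E(u)z=z+\ip{e}{z}u-\ip{u}{z}e-\tfrac{1}{2}\ip{u}{u}\ip{e}{z}e. \]

\begin{lemma}
\label{eichler}
Let $u$, $u'$ and $b$ be orthogonal to $e$, with $\ip{b}{b}=1$, and let $\varphi\in\hat{A}[1/\delta]$. Then:
\begin{enumerate}
\item $E(u)E(u')=E(u+u')$.
\item $\alpha E(u)\alpha^{-1}=E(\alpha u)$ for every isometry $\alpha$ fixing $e$.
\item $E(-\varphi b)=R_{b+\varphi e/2}R_{b}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the equations $\ip{e}{E(u')z}=\ip{e}{z}$ and $\ip{u}{E(u')z}=\ip{u}{z}+\ip{u}{u'}\ip{e}{z}$. Part (2) is immediate from the definition. For (3), we have $\ip{b+\varphi e/2}{R_{b}z}=-\ip{b}{z}+\varphi\ip{e}{z}/2$. Therefore
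\[ R_{b+\varphi e/2}R_{b}z=z-\varphi\ip{e}{z}b+\varphi\ip{b}{z}e-\tfrac{1}{2}\varphi^{2}\ip{e}{z}e. \qedhere \]
\end{proof}

\section{Positive Polynomials on the Ball}

Throughout this section $d\geq1$, and
\[ A=\R[x_{1},\dots,x_{d}], \quad B=\R[x_{1},\dots,x_{d-1}], \quad t=x_{d}, \quad \rho=1-|x|^{2}. \]
We prove that a polynomial which is strictly positive on the closed unit ball lies in $q^{2}\rho+\Sigma_{2^{d+3}}$ for some $q\in A$.

We view $\R^{d}$ as a family of lines over $\R^{d-1}$. We first push the denominator of Proposition \ref{mahe} down into $B$, and we then remove it by clutching.

\begin{lemma}
\label{extend}
If $f\in A$ and $f>1$ on the closed unit ball, then there is $q\in A$ such that $f-1-q^{2}\rho$ has positive infimum on $\R^{d}$.
\end{lemma}
\begin{proof}
Choose $\eta>0$ so that $f-1\geq\eta$ wherever $|x|^{2}\leq1+2\eta$, and put $q=(|x|^{2}/(1+\eta))^{M}$. On the unit ball, $q^{2}\rho\leq(1+\eta)^{-2M}$. Outside it, $q^{2}\rho\leq0$. Where $|x|^{2}\geq1+2\eta$, we have $-q^{2}\rho\geq2\eta(|x|^{2}/(1+\eta))^{2M}$, and this exceeds $|f|+2$ throughout that region once $M$ is large. So any large $M$ will do.
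\end{proof}

\begin{prop}
\label{onevariable}
Let $F\in A$ have positive infimum on $\R^{d}$, and let $n_{0}=2^{d+2}+d$. After an orthogonal change of coordinates, there are $\delta\in B$ with no zeros in $\R^{d-1}$ and $v\in A[1/\delta]^{n_{0}}$ with $F=|v|^{2}$.
\end{prop}
\begin{proof}
Choose $\varepsilon>0$ with $F-\varepsilon^{2}$ strictly positive. By Proposition \ref{mahe} we have $s^{2}(F-\varepsilon^{2})=|g'|^{2}$, where $s=1+|a|^{2}$. Put
\[ g=\big(\varepsilon(1-|a|^{2}),\ 2\varepsilon a,\ g'\big). \]
This vector has $1+\ell(d)+2^{d+1}-1=n_{0}$ entries, and
\begin{equation}
\label{primitive}
|g|^{2}=s^{2}F, \qquad g_{1}\equiv2\varepsilon \pmod{s}.
\end{equation}
If $s$ is constant we are done. Otherwise let $n$ be its total degree. Rotate the coordinates so that the coefficient $c$ of $t^{n}$ in $s$ is a nonzero real number.

Let $B'$ be any commutative $B$-algebra. We can divide by $s$ in $B'[t]$, writing $r=s\quo(r)+\rem(r)$ with $\deg_{t}\rem(r)<n$. The maps $\quo$ and $\rem$ are $B'$-linear and commute with change of $B'$. Let $P(B')$ be the module of vectors in $B'[t]^{n_{0}}$ of degree at most $n$ in $t$. For $y\in P(B')$, let $y_{\infty}\in(B')^{n_{0}}$ be the coefficient of $t^{n}$, and put
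\[ \Phi(y)=\Big(\big(\rem(g_{1}y_{i}-y_{1}g_{i})\big)_{2\leq i\leq n_{0}},\ \rem\big(\quo\ip{y}{g}\big)\Big). \]

Suppose that $\Phi(y)=0$. By (\ref{primitive}), the vanishing of the first $n_{0}-1$ components means that $y=\lambda g+sz$, with $\lambda\in B'[t]$ and $z\in B'[t]^{n_{0}}$. Then $\ip{y}{g}=s(\lambda sF+\ip{z}{g})$. So the vanishing of the last component means that $s$ divides $\ip{z}{g}$. In particular,
\begin{equation}
\label{divides}
s^{2}\ \text{ divides }\ \ip{y}{g}.
\end{equation}
If $y'=\lambda'g+sz'$ is a second vector in the kernel of $\Phi$, then
\[ \ip{y}{y'}=\lambda\lambda's^{2}F+\lambda s\ip{g}{z'}+\lambda's\ip{z}{g}+s^{2}\ip{z}{z'} \]
is divisible by $s^{2}$. Its degree in $t$ is at most $2n$, so by comparing leading coefficients we get
\begin{equation}
\label{gram}
\ip{y}{y'}=c^{-2}\ip{y_{\infty}}{y'_{\infty}}\,s^{2}.
\end{equation}

Now $\Psi(y)=(\Phi(y),y_{\infty})$ defines a $B$-linear map between free $B$-modules that both have rank $n_{0}(n+1)$. Let $\delta\in B$ be its determinant. Take $B'=\R$, made a $B$-algebra by evaluation at a point of $\R^{d-1}$. If $\Psi(y)=0$, then $|y|^{2}=0$ in $\R[t]$ by (\ref{gram}), and so $y=0$. Hence $\delta$ has no real zeros.

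Finally take $B'=B[1/\delta]$, over which $\Psi$ is invertible. For $1\leq i\leq n_{0}$ there is $y^{(i)}\in P(B')$ in the kernel of $\Phi$ whose leading coefficient $y^{(i)}_{\infty}$ is $c$ times the $i$-th standard basis vector. By (\ref{gram}), the vectors $y^{(i)}/s$ form an orthonormal basis over the field of fractions of $A$. The coordinates of $g/s$ in this basis are $v_{i}=\ip{y^{(i)}}{g}/s^{2}$. They lie in $B'[t]=A[1/\delta]$ by (\ref{divides}), and $|v|^{2}=|g/s|^{2}=F$.
\end{proof}

We next set up the module to be clutched. Put $N=2^{d+2}+d+1$, and let $V=V_{1}\oplus V_{2}$ be the following orthogonal sum of free $A$-modules. The module $V_{1}$ has an orthogonal basis $b_{0},b_{1},\dots,b_{N}$, with
\[ \ip{b_{0}}{b_{0}}=\rho, \qquad \ip{b_{i}}{b_{i}}=1 \quad (1\leq i\leq N). \]
We identify $A^{N}$ with the span of $b_{1},\dots,b_{N}$. The module $V_{2}$ is $A\oplus A^{\ell(d-1)}$ with the standard form, and we write $b_{*}=(1,0)$ for its first basis vector. We have
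\[ N+1+\ell(d-1)=5\cdot2^{d}+2d+1\leq2^{d+3}. \]
So every value $\ip{z}{z}$ with $z\in V$ lies in $q^{2}\rho+\Sigma_{2^{d+3}}$ for some $q\in A$.

Let $\delta\in B$ be nonconstant with no zeros in $\R^{d-1}$, and use the notation of Section 2. By Lemma \ref{level}, applied to $B/\delta B$, there are $y\in B^{\ell(d-1)}$ and $h\in B$ with $1+|y|^{2}=\delta h$. The binomial series for $(1-\delta h)^{-1/2}$ converges in $\hat{A}$, and we put
\[ e=\big(1,\ (1-\delta h)^{-1/2}y\big)\in\hat{V}_{2}. \]
Then $\ip{e}{e}=0$ and $\ip{e}{b_{*}}=1$. Let $e_{K}$ be the vector obtained by keeping only the terms of degree less than $K$ in $\delta h$ in the series. It has entries in $B$, and
\[ e_{K}-e\in\delta^{K}\hat{V}, \qquad \ip{e_{K}}{e_{K}}\in\delta^{K}B. \]
All Eichler transformations below are formed with this $e$.

In the next two lemmas we assume the following inductive hypothesis.

\medskip
\noindent (H) \emph{Every element of $B$ that is strictly positive on the closed unit ball of $\R^{d-1}$ lies in $q^{2}(1-x_{1}^{2}-\dots-x_{d-1}^{2})+\Sigma_{2^{d+2}}(B)$ for some $q\in B$.}
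\medskip

\begin{lemma}
\label{generator}
For every $\varphi\in B[1/\delta]$, the isometry $E(-\varphi b_{1})$ is approximable.
\end{lemma}
\begin{proof}
By Lemma \ref{eichler}(3), it suffices to show that $b_{1}+\varphi e/2$ is a limit of vectors $\nu\in V[1/\delta]$ with $\ip{\nu}{\nu}=1$.

Fix $k\geq0$ with $\delta^{k}\varphi\in B$. Let $L\geq1$, and put $K=2L+2k$. Then $\varphi^{2}\ip{e_{K}}{e_{K}}\in\delta^{2L}B$. The function $\delta^{-K}$ is continuous on the closed unit ball of $\R^{d-1}$. So, by the Weierstrass approximation theorem, there is $\kappa\in1+\delta^{K}B$ so small on that ball that
\[ H=\delta^{-2L}\Big(1-\kappa^{2}\big(1+\tfrac{1}{4}\varphi^{2}\ip{e_{K}}{e_{K}}\big)\Big) \]
is strictly positive there. Our congruences show that $H\in B$.

Since $1-x_{1}^{2}-\dots-x_{d-1}^{2}=\rho+t^{2}$, hypothesis (H) gives
\[ H=q^{2}\rho+(qt)^{2}+|w'|^{2}, \qquad q\in B, \quad w'\in B^{2^{d+2}}. \]
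As $N-1\geq2^{d+2}+1$, there is a vector $w$ in the $A$-span of $b_{0},b_{2},\dots,b_{N}$ with $\ip{w}{w}=H$. The vectors $b_{1}$, $e_{K}$ and $w$ are mutually orthogonal. Hence
\[ \nu_{L}=\kappa\big(b_{1}+\tfrac{1}{2}\varphi e_{K}\big)+\delta^{L}w \]
satisfies $\ip{\nu_{L}}{\nu_{L}}=1$. Moreover $\nu_{L}-(b_{1}+\varphi e/2)\in\delta^{L}\hat{V}$. Let $L\rightarrow\infty$.
\end{proof}

Lemma \ref{generator} does not allow coefficients that depend on the last variable $t$. We bring in that variable by conjugation.

\begin{lemma}
\label{allgenerators}
For every $v\in A[1/\delta]^{N}$, the isometry $E(v)$ is approximable.
\end{lemma}
\begin{proof}
Let $\mathcal{U}$ be the set of $u\in V_{1}[1/\delta]$ such that $E(\varphi u)$ is approximable for all $\varphi\in B[1/\delta]$. By Lemma \ref{eichler}(1), it is a $B[1/\delta]$-module. By Lemma \ref{eichler}(2), it is stable under every isometry of $V_{1}$, since such an isometry extends by the identity on $V_{2}$. In particular $\mathcal{U}$ is stable under permutations and sign changes of $b_{1},\dots,b_{N}$. By Lemma \ref{generator}, it contains $b_{1}$.

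Consider the vector
\[ \xi=b_{0}+tb_{2}+x_{1}b_{3}+\dots+x_{d-1}b_{d+1}\in V_{1}. \]
It is orthogonal to $b_{1}$, and $\ip{\xi}{\xi}=\rho+|x|^{2}=1$. So the reflection in $(b_{1}-\xi)/\sqrt{2}$ is an isometry of $V_{1}$ carrying $b_{1}$ to $\xi$. If $p\in A$ and $pb_{1}\in\mathcal{U}$, it follows that $p\xi\in\mathcal{U}$. Changing the sign of $b_{2}$ and subtracting, we get $tpb_{2}\in\mathcal{U}$, and hence $tpb_{1}\in\mathcal{U}$.

By induction, $t^{j}b_{i}\in\mathcal{U}$ for all $j\geq0$ and $1\leq i\leq N$. These vectors span $A[1/\delta]^{N}$ over $B[1/\delta]$.
\end{proof}

\begin{theorem}
\label{ball}
Let $f\in\R[x_{1},\dots,x_{d}]$ be strictly positive on the closed ball $\{|x|\leq r\}$, where $r>0$. Then
\[ f=q^{2}(r^{2}-|x|^{2})+\sigma \]
for some polynomial $q$ and some sum $\sigma$ of $2^{d+3}$ squares of polynomials.
\end{theorem}
\begin{proof}
We use induction on $d$. With no variables the statement is trivial, so we may assume (H). By scaling the variables and $f$, we may also assume that $r=1$ and that $f>1$ on the ball.

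By Lemma \ref{extend}, we have $f=1+q^{2}\rho+F$, where $F$ has positive infimum. Orthogonal changes of coordinates preserve $\rho$. So by Proposition \ref{onevariable} we may assume that $F=|v|^{2}$, where $v\in A[1/\delta]^{N}$ and $\delta\in B$ has no real zeros. (We have padded $v$ with one zero entry.) If $\delta$ is constant we are done.

Otherwise put
\[ z=b_{*}+qb_{0}+v\in V[1/\delta]. \]
Then $\ip{z}{z}=f$, $\ip{e}{z}=1$ and $\ip{v}{z}=F$. Therefore
\[ E(-v)z=z-v+Fe-\tfrac{1}{2}Fe=b_{*}+qb_{0}+\tfrac{1}{2}Fe\in\hat{V}. \]
So $z$ lies in the clutched module $M(E(-v))$. The isometry $E(-v)$ is approximable by Lemma \ref{allgenerators}. By Proposition \ref{values}, there is $z'\in V$ with $\ip{z'}{z'}=f$, and this is a representation of the required form.
\end{proof}

We obtain a form of Putinar's theorem \cite{putinar} in which each constraint is multiplied by a single square.

\begin{cor}
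\label{putinarcor}
Let $f,h_{1},\dots,h_{k}\in\R[x_{1},\dots,x_{d}]$, and let $r>0$. Suppose that $f$ is strictly positive on $\{|x|\leq r,\ h_{1}\geq0,\dots,h_{k}\geq0\}$. Then
\[ f=\sigma+q_{0}^{2}(r^{2}-|x|^{2})+q_{1}^{2}h_{1}+\dots+q_{k}^{2}h_{k}, \]
where the $q_{i}$ are polynomials and $\sigma$ is a sum of $2^{d+3}$ squares of polynomials.
\end{cor}
\begin{proof}
Put $u_{i}=M\max(-h_{i},0)$. By compactness, $f-\sum u_{i}^{2}h_{i}$ is strictly positive on the ball when $M$ is large. This remains true if each $u_{i}$ is replaced by a polynomial $q_{i}$ sufficiently close to it on the ball. Apply Theorem \ref{ball} to $f-\sum q_{i}^{2}h_{i}$.
\end{proof}

\section{Positive Polynomials on Compact Real Varieties}

Throughout this section $A$ is a nonzero affine algebra of dimension at most $d$. If we simply embedded $X(A)$ in a ball, the resulting bound would depend on the equations of $A$. We avoid this by means of Noether normalization, which lets us apply Theorem \ref{ball} in at most $d+4$ variables.

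\begin{lemma}
\label{integral}
Let $x_{1},\dots,x_{k}\in A$, let $r>0$, and put $\rho=r^{2}-\sum x_{i}^{2}$. Suppose that $t\in A$ is integral over the subalgebra generated by the $x_{i}$. Then there are a real number $C>0$ and an element $q\in A$ with
\[ C-t\in q^{2}\rho+\Sigma_{2^{k+5}+2}(A). \]
\end{lemma}
\begin{proof}
Let $Y=(Y_{1},\dots,Y_{k})$ and $T$ be indeterminates. Choose $P\in\R[Y,T]$, monic of degree $n\geq2$ in $T$, with $P(x,t)=0$. For a large constant $K$, the polynomial
\[ H=K-T^{2}+P^{2} \]
is strictly positive on $\{|Y|\leq r\}\times\R$. It is monic of degree $2n$ in $T$.

Put $u=(1-T^{2})/(1+T^{2})$ and $v=2T/(1+T^{2})$. For $0\leq j\leq2n$, the function $T^{j}/(1+T^{2})^{n}$ is a product of $n$ factors, each equal to $(1+u)/2$, $v/2$ or $(1-u)/2$. So $H/(1+T^{2})^{n}=p(Y,u,v)$ for a polynomial $p$ in $k+2$ variables. Regard $u$ and $v$ for the moment as independent variables. Then $p$ is strictly positive where $|Y|\leq r$ and $u^{2}+v^{2}=1$; at $(u,v)=(-1,0)$, which corresponds to $T=\infty$, its value is $1$. By compactness, for large $M$ the polynomial $p+M(1-u^{2}-v^{2})^{2}$ is strictly positive on the ball $|Y|^{2}+u^{2}+v^{2}\leq r^{2}+1$.

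Apply Theorem \ref{ball} to this polynomial, substitute the expressions for $u$ and $v$, and multiply by a large even power of $1+T^{2}$. For some $j\geq1$ we get an identity
\[ (1+T^{2})^{j}H=q_{0}^{2}(r^{2}-|Y|^{2})+\sigma, \qquad \sigma\in\Sigma_{2^{k+5}}(\R[Y,T]), \]
with $q_{0}\in\R[Y,T]$. Put $G(T)=(1+T^{2})^{j}(K-T^{2})$. Evaluating at $(x,t)$, we find that $G(t)\in q^{2}\rho+\Sigma_{2^{k+5}}(A)$, where $q=q_{0}(x,t)$.

The polynomial $-G$ has even degree and positive leading coefficient. So, for large $C$, the polynomial $C-T-G(T)$ is nonnegative on $\R$, and is thus a sum of two squares. Evaluate it at $t$ and add.
\end{proof}

\begin{prop}
\label{bounded}
Suppose that $X(A)$ is compact, and let $u_{1},u_{2}\in A$. Then there is a real number $R>0$ such that $R^{2}-u_{1}^{2}-u_{2}^{2}$ is a sum of $139\cdot2^{d}$ squares in $A$.
\end{prop}
\begin{proof}
By Noether normalization there are $x_{1},\dots,x_{d}\in A$ such that $A$ is integral over the subalgebra they generate. Choose $r>0$ so that
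\[ \rho=r^{2}-x_{1}^{2}-\dots-x_{d}^{2}-u_{1}^{2}-u_{2}^{2} \]
is strictly positive. Apply Proposition \ref{mahe} to $\rho$, and put $S=(1+|a|^{2})^{2}$. Then $S$ is a square, and
\[ S\rho\in\Sigma_{2^{d+1}-1}, \qquad S-1=2|a|^{2}+(|a|^{2})^{2}\in\Sigma_{2^{d+1}+d+1}. \]

By Lemma \ref{integral} with $k=d+2$, we have $C-S\in q^{2}\rho+\Sigma_{2^{d+7}+2}$ for some $C>0$. Multiplying by the square $S$, we get $S(C-S)\in\Sigma_{2^{d+7}+2^{d+1}+1}$. Put $C_{1}=(C+1)^{2}/4$. Then
\[ C_{1}-S=S(C-S)+\big(S-\tfrac{1}{2}(C+1)\big)^{2}\in\Sigma_{2^{d+7}+2^{d+1}+2}. \]
Finally,
\[ r^{2}C_{1}-u_{1}^{2}-u_{2}^{2}=S\rho+r^{2}(C_{1}-S)+S\sum_{i=1}^{d}x_{i}^{2}+(S-1)(u_{1}^{2}+u_{2}^{2}). \]
The number of squares on the right is at most
\[ (2^{d+1}-1)+(2^{d+7}+2^{d+1}+2)+d+2(2^{d+1}+d+1)=136\cdot2^{d}+3(d+1), \]
and $d+1\leq2^{d}$.
\end{proof}

We can now prove our main result.

\begin{theorem}
\label{main}
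Let $A$ be an affine algebra of dimension at most $d$ such that $X(A)$ is compact. Then every strictly positive element of $A$ is a sum of $2^{d+8}$ squares in $A$.
\end{theorem}
\begin{proof}
Let $f$ be strictly positive, and choose $\varepsilon>0$ so that $f-\varepsilon$ is still strictly positive. By Proposition \ref{mahe} there is $S\in A$ with
\[ S(f-\varepsilon)\in\Sigma_{2^{d+1}-1}, \qquad S-1\in\Sigma_{2^{d+1}+d+1}. \]
By Proposition \ref{bounded} there is $R>0$ with $R^{2}-f^{2}-S^{2}\in\Sigma_{139\cdot2^{d}}$.

In the plane with coordinates $(Y,Z)$, the function $Y$ is strictly positive on the set
\[ \{Y^{2}+Z^{2}\leq R^{2},\ Z(Y-\varepsilon)\geq0,\ Z-1\geq0\}. \]
So Corollary \ref{putinarcor} gives an identity
\[ Y=\sigma+q_{0}^{2}(R^{2}-Y^{2}-Z^{2})+q_{1}^{2}Z(Y-\varepsilon)+q_{2}^{2}(Z-1) \]
in $\R[Y,Z]$, with $\sigma\in\Sigma_{32}$. Substitute $Y=f$ and $Z=S$. This writes $f$ as a sum of at most
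\[ 32+139\cdot2^{d}+(2^{d+1}-1)+(2^{d+1}+d+1)\leq176\cdot2^{d}<2^{d+8} \]
squares.
\end{proof}

We turn to the consequences announced at the beginning. The first is Schm\"udgen's theorem with a bound on the number of squares.

\begin{cor}
\label{schmudgencor}
Let $h_{1},\dots,h_{k}\in A$, and suppose that the set $K=\{h_{1}\geq0,\dots,h_{k}\geq0\}\subset X(A)$ is compact. If $f\in A$ is strictly positive on $K$, then
\[ f=\sum_{I\subset\{1,\dots,k\}}\sigma_{I}\prod_{i\in I}h_{i}, \qquad \sigma_{I}\in\Sigma_{2^{d+8}}(A). \]
\end{cor}
\begin{proof}
Let $A'=A[y_{1},\dots,y_{k}]/(y_{1}^{2}-h_{1},\dots,y_{k}^{2}-h_{k})$. This is a free $A$-module with basis $y_{I}=\prod_{i\in I}y_{i}$, so $\dim A'\leq d$. The set $X(A')$ is compact and projects onto $K$. By Theorem \ref{main}, we have $f=\sum_{j}F_{j}^{2}$ with $2^{d+8}$ elements $F_{j}=\sum_{I}F_{j,I}\,y_{I}$ of $A'$. Comparing the coefficients of $y_{\emptyset}=1$ gives the formula, with $\sigma_{I}=\sum_{j}F_{j,I}^{2}$.
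\end{proof}

\begin{cor}
\label{fejer}
Every strictly positive trigonometric polynomial on the torus $T^{d}$ has the form $|p_{1}|^{2}+\dots+|p_{m}|^{2}$, where $m=2^{d+7}$ and $p_{j}\in\C[z_{1},\dots,z_{d}]$.
\end{cor}
\begin{proof}
The real-valued trigonometric polynomials form an affine algebra of dimension $d$ whose set of real points is $T^{d}$. Apply Theorem \ref{main}, and group the squares in pairs as $a^{2}+b^{2}=|a+ib|^{2}$. Multiplying $a+ib$ by a monomial removes the negative exponents and does not change the modulus.
\end{proof}

The next corollary combines Reznick's denominators with a number of squares of Pfister's order.

\begin{cor}
\label{reznickcor}
Let $F$ be a positive definite form in $x_{0},\dots,x_{d}$. Then there is $j\geq0$ such that $(x_{0}^{2}+\dots+x_{d}^{2})^{j}F$ is a sum of $2^{d+8}$ squares of forms.
\end{cor}
\begin{proof}
Let $A$ be the algebra of fractions $G/|x|^{2k}$, where $k\geq0$ and $G$ is a form of degree $2k$. It is the coordinate ring of the complement of the quadric $|x|^{2}=0$ in projective $d$-space. So $\dim A=d$ and $X(A)=\R P^{d}$. If $F$ has degree $2n$, then $F/|x|^{2n}$ is a strictly positive element of $A$. Apply Theorem \ref{main} and clear denominators.
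\end{proof}

By a polynomial map $X(A)\rightarrow S^{m}$ we mean a map given by a vector $\nu\in A^{m+1}$ with $|\nu|^{2}=1$. Bochnak and Kucharz \cite{bochnak} proved that null-homotopic maps to spheres can be approximated by \emph{regular} maps, which may have denominators. For polynomial maps $m$ must be large compared with the dimension, since Wood \cite{wood} showed that every polynomial map $S^{d}\rightarrow S^{m}$ with $d\geq2m$ is constant.

\begin{cor}
\label{weierstrass}
Suppose that $X=X(A)$ is compact and that $m>2^{d+8}$. Then every continuous map $X\rightarrow S^{m}$ is a uniform limit of polynomial maps.
\end{cor}
\begin{proof}
Let $\mathcal{G}$ be the closure of the image of $O_{m+1}(A)$ in the group $C(X,O(m+1))$, and let $b$ be the first standard basis vector.

Let $\theta:X\rightarrow\R$ be continuous. By the Stone--Weierstrass theorem there are $p\in A^{2}$ arbitrarily close to $(\cos\theta,\sin\theta)$ with $|p|<1$ on $X$. By Theorem \ref{main}, we have $1-|p|^{2}=|w|^{2}$ with $w\in A^{m-1}$. Then $\nu=(p,w)$ is a polynomial map close to $(\cos\theta,\sin\theta,0,\dots,0)$. So $R_{\nu}R_{b}$ is close to the rotation through the angle $2\theta$ in the first coordinate plane, and that rotation lies in $\mathcal{G}$. The same holds for every coordinate plane.

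By the inverse function theorem, every element of $C(X,O(m+1))$ near the identity is a product of such rotations. Hence $\mathcal{G}$ contains the identity component. Now $X$ is a compact polyhedron of dimension less than $m$, so every continuous map $X\rightarrow S^{m}$ is null-homotopic. By the homotopy lifting property, it has the form $\gamma b$ with $\gamma$ in the identity component. Approximate $\gamma$ by elements of $O_{m+1}(A)$.
\end{proof}

\section{Further Directions}

Let $P(d)$ be the least number of squares that suffices in Theorem \ref{main} for all algebras of dimension at most $d$. Dai, Lam and Peng \cite{dlp} showed that $-1$ is not a sum of $d$ squares in $\R[x_{0},\dots,x_{d}]/(1+x_{0}^{2}+\dots+x_{d}^{2})$. This algebra has dimension $d$ and no real points, so
\[ d+1\leq P(d)\leq2^{d+8}. \]
We have made no effort to optimize the constant $2^{8}$, and we do not know whether $P(d)\leq2^{d}$. The exponential growth enters our argument only through Theorem \ref{artinpfister}.

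We have given no bounds for the degrees of the squares. On the sphere $S^{d}$ with $d\geq3$, these cannot depend on the degree of $f$ alone. Indeed, by \cite{cdlr} there is a sum of squares $f$ on $S^{d}$ that is not a sum of $2^{d+8}$ squares. If the representations of $f+\varepsilon$ given by Theorem \ref{main} had bounded degree as $\varepsilon\rightarrow0$, then a subsequence would converge to such a representation of $f$. It would be useful to know how fast the degrees must grow, since this measures the cost of fixing the rank in sum-of-squares optimization.

\end{document}
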